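# Caffarelli's Hölder exponent is dimension-free: optimal transport between rough densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that strictly convex solutions of $\lambda\le\det D^2u\le\Lambda$ are locally $C^{1,\alpha}$ with $\alpha=\sqrt{\lambda/\Lambda}$, in every dimension. This exponent is optimal up to an absolute factor in every dimension $n\ge3$. The same argument extends Caffarelli's contraction theorem to rough densities, with dimension-free constants. Measurable perturbations of the potentials with total oscillation $\delta$ leave the Brenier map uniformly Hölder with exponent $e^{-\delta/2}$, again of optimal order. Dini perturbations leave it Lipschitz. The proofs use a three-point maximum principle that never differentiates the equation. As a complement, we find the exact constant in the conjecture of Fathi, Mikulincer and Shenfeld.

## 1. Introduction

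Throughout, $\mu=e^{-V}dx$ and $\nu=e^{-W}\mathbf 1_\Omega\,dy$ are probability measures on $\mathbb R^n$. The set $\Omega$ is open and convex, and $V:\mathbb R^n\to\mathbb R$, $W:\Omega\to\mathbb R$ are Borel and locally bounded. The Brenier map $T=\nabla\phi$ is the unique gradient of a convex function pushing $\mu$ to $\nu$ [M]. Estimates on $T$ include the assertion that it has a continuous representative. We write $\gamma_n$ for the standard Gaussian measure and $\Phi$ for the distribution function of $\gamma_1$.

### Previous results

**Local theory.** Caffarelli [C1, C2] proved that strictly convex Alexandrov solutions of
$$\lambda\le\det D^2u\le\Lambda \tag{1.1}$$
are $C^{1,\alpha}_{\rm loc}$ for some $\alpha=\alpha(n,\Lambda/\lambda)>0$. This is the basic regularity theorem for optimal transport between measurable densities. Forzani and Maldonado [FM] gave an explicit, dimension-dependent exponent. Wang's examples [W] show that the exponent must degenerate as $\lambda/\Lambda\to0$, and that a continuous right-hand side does not give $C^{1,1}$ regularity.

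**Global dimension-free theory.** Caffarelli's contraction theorem [C3] says that $T$ is $1$-Lipschitz if $D^2V\le I\le D^2W$. Kolesnikov [K] and Gozlan and Sylvestre [GS] extended it to general moduli of smoothness and convexity. For nonconvex $W$, the bounds of [GS] control only large scales. For instance, they give $|T(x)-T(x')|\le 8L+|x-x'|$ for $L$-Lipschitz perturbations of the Gaussian potential.

Fathi, Mikulincer and Shenfeld [FMS] conjectured that the Brenier map from $\gamma_n$ to such a perturbation has a dimension-free Lipschitz constant. Gwóźdź [G2] proved this with the constant $\exp(4L^2+\log L+O(1))$, and also treated Lipschitz perturbations of both marginals. In [G1] she obtained dimension-free bounds for semi-log-concave targets with compact convex support, sharp when the source is Gaussian.

Thus the local theory allows rough densities but depends on the dimension. The dimension-free continuity estimates require a target potential that is convex up to a perturbation with at least one bounded derivative. They do not cover Hölder perturbations, or the bounded perturbations of the Holley–Stroock principle [HS]. We show that roughness and dimension-free estimates are compatible.

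### New results

**Theorem A.** Let $V=V_0+a$ and $W=W_0+b$, where $|x|^2/2-V_0$ and $W_0-|y|^2/2$ are finite and convex on $\mathbb R^n$ and $\Omega$ respectively.

1. If $a,b$ are bounded and $\operatorname{osc}a+\operatorname{osc}b\le\delta$, then
$$|T(x)-T(x')|\le 9\sqrt{1+2\delta}\;|x-x'|^{\alpha}\quad\text{for }|x-x'|\le1,\qquad \alpha=e^{-\delta/2}.$$
2. If $a,b$ have a concave modulus of continuity $\eta$ with $\int_0^1\eta(s)\,ds/s<\infty$, then $T$ is globally Lipschitz, with a constant depending only on $\eta$.
3. There is an absolute constant $C$ such that, whenever $n\ge3$ and $Ce^{-\delta/2}<1$, some pair of measures as in part 1 has a Brenier map that is not locally Hölder with exponent $Ce^{-\delta/2}$.

**Theorem B.** Let $0<\lambda<\Lambda$.

1. In every dimension, every strictly convex Alexandrov solution of (1.1) belongs to $C^{1,\alpha}_{\rm loc}$ with
$$\alpha=\sqrt{\lambda/\Lambda}.$$
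2. There is an absolute constant $C$ such that, whenever $n\ge3$ and $\beta:=C\sqrt{\lambda/\Lambda}<1$, some strictly convex solution is not in $C^{1,\beta}_{\rm loc}$.

So, for $n\geq 3$, the best exponent in Caffarelli's theorem lies between $\sqrt{\lambda/\Lambda}$ and $C\sqrt{\lambda/\Lambda}$. We do not determine its exact value, nor its order when $n=2$.

Parts 1 and 2 of Theorem A follow from a general estimate. As in [GS], put
$$M_t^F(x_0,x_1)=(1-t)F(x_0)+tF(x_1)-F((1-t)x_0+tx_1).$$

**Theorem C.** Let $\varepsilon_V,\varepsilon_W:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing. They need not vanish at $0$. Assume that, for all $t\in[0,1]$, $x_i\in\mathbb R^n$ and $y_i\in\Omega$,
$$M_t^V(x_0,x_1)\le\varepsilon_V(|x_1-x_0|),\qquad M_t^W(y_0,y_1)\ge-\varepsilon_W(|y_1-y_0|). \tag{H1}$$
Let $R,P>0$ be such that
$$M_{1/2}^W(y_0,y_1)>\varepsilon_V(2R)\quad\text{whenever }y_0,y_1\in\Omega,\ |y_1-y_0|>P. \tag{H2}$$
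Then $|T(x)-T(x')|\le\omega(|x-x'|)$ for $0<|x-x'|\le R$, where $\omega$ is defined by
$$\int_{\omega(r)}^{4P}e^{\varepsilon_W(p)/2}\,\frac{dp}{p}=\int_r^Re^{-\varepsilon_V(s)/2}\,\frac{ds}{s}. \tag{1.2}$$

If $\Omega$ is bounded, (H2) holds vacuously with $P=\operatorname{diam}\Omega$. So Theorem C also covers measurable densities on convex bodies that are bounded above and below.

Our last result gives exact constants for a Gaussian source.

**Theorem D.** Let $0<\ell\le\infty$ and $w\in C^1[0,\ell)$. Assume that $w(0)=0$, $w'(0)\le0$, $w'$ is convex, and $Z=2\int_0^\ell e^{-w}<\infty$. Let $\mu=\gamma_n$ and $\operatorname{diam}\Omega\le2\ell$. Let $W$ be locally Lipschitz with
$$\Big\langle\nabla W(y_1)-\nabla W(y_0),\frac{y_1-y_0}{|y_1-y_0|}\Big\rangle\ge2w'\Big(\frac{|y_1-y_0|}2\Big)\quad\text{for a.e. }(y_0,y_1). \tag{1.3}$$
Then $\operatorname{Lip}(T)\le Z/\sqrt{2\pi}$.

In particular, if $W=W_0+b$ with $W_0-|y|^2/2$ convex and $b$ $L$-Lipschitz, then
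$$\operatorname{Lip}(T)\le2\Phi(L)\,e^{L^2/2}. \tag{1.4}$$
In every dimension, equality holds for $\nu\propto e^{L|\langle y,e_1\rangle|}\gamma_n$.

Thus the one-dimensional example computed in [GS] is exactly extremal. For quadratic $w$ and finite $\ell$, Theorem D is due to Gwóźdź [G1]. Our proof uses her two-point comparison, which is in the spirit of [AC]. We add the extension to the general moduli (1.3), and hence (1.4).

### The method

Theorems A–C come from maximizing $M_t^u(x_0,x_1)-t(1-t)m(|x_1-x_0|)$, the expression that defines the modulus of smoothness in [GS]. Maximum principles with $t=1/2$ go back to [C3, K], and penalizing the increment is in the spirit of [IL]. The function used in [G2] is the limit of $M_t^u/t$ as $t\to0$, and its use requires differentiating the equation.

The new step is to maximize over $t$ as well. The middle point can then move in the direction opposite to the endpoints. This forces a definite gap between the Hessian determinants at the three points, which contradicts the equation.

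## 2. The three-point principle

Write $A[h]=\langle Ah,h\rangle$. Let $u$ be $C^2$ on an open convex set, with $D^2u>0$. For a point $z$, a vector $h$ and $t\in[0,1]$, set
$$r=|h|,\qquad x_0=z-th,\qquad x_1=z+(1-t)h,$$
$$G(z,h,t)=(1-t)u(x_0)+tu(x_1)-u(z).$$
With $\mathcal R(x,h)=u(x+h)-u(x)-\langle\nabla u(x),h\rangle\ge0$, we have
$$G(z,h,t)=(1-t)\mathcal R(z,-th)+t\,\mathcal R(z,(1-t)h). \tag{2.1}$$
We use the notation
$$y_i=\nabla u(x_i),\quad y=\nabla u(z),\quad A_i=D^2u(x_i),\quad A=D^2u(z),\quad \bar A=(1-t)A_0+tA_1 .$$
Then
$$\nabla_zG=(1-t)y_0+ty_1-y,\qquad\nabla_hG=t(1-t)(y_1-y_0),\qquad D_z^2G=\bar A-A. \tag{2.2}$$

For $\beta\in\mathbb R$, consider the variation
$$z(s)=z-\beta sh,\qquad h(s)=h,\qquad t(s)=t-(1+\beta)s. \tag{2.3}$$
The endpoints become $x_0+sh$ and $x_1+sh$. Hence, at $s=0$,
$$\frac{d^2G}{ds^2}=\bar A[h]-\beta^2A[h]-2(1+\beta)\langle y_1-y_0,h\rangle,\qquad \frac{d^2}{ds^2}\,t(1-t)=-2(1+\beta)^2. \tag{2.4}$$

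**Lemma 1.** Let $A_0,A_1,A'$ be positive definite and $\bar A=(1-t)A_0+tA_1$. If $\bar A\le A'$ and $\bar A[h]\le\beta^2A'[h]$ for some $h\ne0$, then
$$(\det A_0)^{1-t}(\det A_1)^t\le\beta^2\det A'.$$

*Proof.* The eigenvalues of $(A')^{-1/2}\bar A(A')^{-1/2}$ lie in $(0,1]$, and the smallest is at most $\beta^2$. So $\det\bar A\le\beta^2\det A'$. Conclude by concavity of $\log\det$. ∎

**Lemma 2 (three-point principle).** Let $m$ be positive and $C^1$. Suppose that $F=G-t(1-t)m(r)$ has a local maximum at $(z,h,t)$, with $h\ne0$ and $0<t<1$. Put $\beta=rm'(r)/m(r)-1$. Then
$$y=(1-t)y_0+ty_1,\qquad y_1-y_0=m'(r)\frac hr,\qquad(\det A_0)^{1-t}(\det A_1)^t\le\beta^2\det A .$$

*Proof.* By (2.2), the two identities hold and $\bar A\le A$. By (2.4), along (2.3),
$$0\ge\frac{d^2F}{ds^2}=\bar A[h]-\beta^2A[h]+2(1+\beta)\big((1+\beta)m-rm'\big)=\bar A[h]-\beta^2A[h].$$
Apply Lemma 1. ∎

For $m(r)=Cr^{1+\alpha}$ we have $\beta=\alpha$. An interior maximum therefore forces $\lambda/\Lambda\le\alpha^2$, which explains the exponent.

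We also need a standard consequence of convexity.

**Lemma 3.** Let $r=|x-x'|>0$. If $\mathcal R(x,h)\le m$ and $\mathcal R(x',h)\le m$ for all $|h|=r$, then $|\nabla u(x)-\nabla u(x')|\le2m/r$.

*Proof.* For $|h|=r$,
$$u(x)+\langle\nabla u(x),x'+h-x\rangle\le u(x'+h)\le u(x')+\langle\nabla u(x'),h\rangle+m.$$
Add the same inequality with $(x,x',h)$ replaced by $(x',x,-h)$. With $q=\nabla u(x)-\nabla u(x')$, we get
$$2\langle q,h\rangle\le2m+\langle q,x-x'\rangle\le2m+|q|r.$$
Take $h$ in the direction of $q$. ∎

## 3. Global estimates

### 3.1 Reduction to regular data

Call the data *regular* if $V$ is smooth, $\Omega$ is bounded and strictly convex, and $W$ is smooth near $\overline\Omega$. For regular data, Caffarelli's regularity theory, in the form given for unbounded domains in [CF], shows that $T:\mathbb R^n\to\Omega$ is a smooth diffeomorphism and
$$\log\det D^2\phi=W(\nabla\phi)-V. \tag{3.1}$$

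It suffices to prove Theorems C and D for regular data. To see this, exhaust $\Omega$ by bounded strictly convex open sets $\Omega_j\Subset\Omega$. Choose mollifiers $\zeta_j$ with radii tending to zero, so small that $W*\zeta_j$ is defined near $\overline{\Omega}_j$ and
$$\|e^{-W*\zeta_j}-e^{-W}\|_{L^1(\Omega_j)}\to0.$$
Let $\mu_j\propto e^{-V*\zeta_j}$ and $\nu_j\propto e^{-W*\zeta_j}\mathbf 1_{\Omega_j}$. Conditions (H1), (H2) and (1.3) are preserved by averaging translates, by restriction, and by adding constants.

Jensen's inequality gives $\int e^{-V*\zeta_j}\le1$, and $V*\zeta_j\to V$ a.e. By the lemmas of Fatou and Scheffé, $\mu_j\to\mu$ in total variation. By construction, $\nu_j\to\nu$ in total variation.

Let $T_j$ be the Brenier map from $\mu_j$ to $\nu_j$. The plans $(\mathrm{id},T_j)_\#\mu_j$ are tight, and each limit point has cyclically monotone support. By uniqueness [M], they converge to $(\mathrm{id},T)_\#\mu$. Every point in the support of this plan is a limit of points $(x_j,T_j(x_j))$. A common modulus of continuity of the $T_j$ therefore passes to $T$ on a set of full measure, and then to its continuous extension.

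The next observation, essentially from [C3], ensures that our extrema are attained.

**Lemma 4.** Let the data be regular. If $|x_k|\to\infty$ and $x_k/|x_k|\to\theta$, then $T(x_k)$ tends to the unique maximizer of $\langle\theta,\cdot\rangle$ on $\overline\Omega$. Consequently, for $u=\phi$, we have $G(z,h,t)\to0$ as $|z|\to\infty$, uniformly for bounded $h$ and $t\in[0,1]$.

*Proof.* Let $\bar y$ be a limit point of $T(x_k)$. Divide $\langle T(x_k)-T(x),x_k-x\rangle\ge0$ by $|x_k|$ and pass to the limit. This gives $\langle\bar y-T(x),\theta\rangle\ge0$ for all $x$. So $\bar y$ is a maximizer, and it is unique by strict convexity.

It follows that $T(z+h)-T(z)\to0$ as $|z|\to\infty$, uniformly for bounded $h$. Now use (2.1). ∎

### 3.2 Proof of Theorem C

Assume that the data are regular, and take $u=\phi$ in Section 2. Whenever $y=(1-t)y_0+ty_1$, equation (3.1) gives
$$\log\frac{(\det A_0)^{1-t}(\det A_1)^t}{\det A}=M_t^W(y_0,y_1)-M_t^V(x_0,x_1). \tag{3.2}$$

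**Step 1: a bound at scale $R$.** This step is a variant of the estimates in [K, GS]. We claim that $G(z,h,\frac12)\le Pr/4$ for $r\le2R$.

Suppose not. The function $G$ is bounded for $r\le 2R$, and Lemma 4 applies. So, for small $\epsilon>0$, the function
$$G(z,h,\tfrac12)-\frac{Pr}4-\frac{\epsilon}{2R-r}$$
attains a positive maximum on $\{r<2R\}$, necessarily with $r>0$. At that point (2.2) gives
$$y=\tfrac12(y_0+y_1),\qquad |y_1-y_0|>P,\qquad \bar A\le A.$$
The left side of (3.2) is nonpositive, by Lemma 1 with $\beta=1$. The right side is positive, by (H1) and (H2). This proves the claim.

For $r\le R$ we deduce
$$\mathcal R(z,h)\le\mathcal R(z,h)+\mathcal R(z,-h)=2G(z,2h,\tfrac12)\le Pr.$$
By (2.1),
$$G(z,h,t)\le2P\,t(1-t)\,r\qquad(r\le R). \tag{3.3}$$

**Step 2: all smaller scales.** Fix $c\in(0,1)$. Define $\omega_c$ by (1.2) with the right side multiplied by $c$. Then $\omega_c$ is positive and $C^1$ on $(0,R]$, with $\omega_c(0+)=0$ and $\omega_c(R)=4P$. Moreover,
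$$\beta(r):=\frac{r\omega_c'(r)}{\omega_c(r)}=c\,\exp\Big(-\frac{\varepsilon_V(r)+\varepsilon_W(\omega_c(r))}2\Big)\in(0,1).$$
Put $m(r)=r\omega_c(r)/2$. Then
$$\frac{rm'}{m}-1=\beta,\qquad 0<m'=\frac{1+\beta}2\,\omega_c\le\omega_c.$$

Consider $F=G-t(1-t)m(r)$ for $z\in\mathbb R^n$, $r\le R$ and $t\in[0,1]$. It vanishes if $r=0$ or $t\in\{0,1\}$. By (3.3), it is nonpositive if $r=R$.

If $F$ is positive somewhere, Lemma 4 shows that it has an interior maximum. There, Lemma 2 and (3.2) give $|y_1-y_0|\le\omega_c(r)$ and
$$M_t^W(y_0,y_1)-M_t^V(x_0,x_1)\le2\log\beta(r)<-\varepsilon_V(r)-\varepsilon_W(\omega_c(r)).$$
This contradicts (H1). Hence $F\le0$.

Divide by $t$ and let $t\to0$. By (2.1), $\mathcal R(z,h)\le m(r)$ for $r\le R$. Lemma 3 now gives $|T(x)-T(x')|\le\omega_c(|x-x'|)$. Let $c\to1$. ∎

### 3.3 Proof of Theorem A, parts 1 and 2

We have
$$M_t^{V_0}(x_0,x_1)\le\frac{|x_1-x_0|^2}8,\qquad M_t^{W_0}(y_0,y_1)\ge\frac{t(1-t)}2|y_1-y_0|^2.$$
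Take $R=1$.

For part 1, (H1) and (H2) hold with
$$\varepsilon_V(s)=\frac{s^2}8+\operatorname{osc}a,\qquad\varepsilon_W=\operatorname{osc}b,\qquad P=2\sqrt{1+2\delta}.$$
Then (1.2) gives
$$\log\frac{4P}{\omega(r)}\ge\alpha\int_r^1e^{-s^2/16}\frac{ds}s\ge\alpha\log\frac1r-\frac1{32}.$$
The claim follows because $8e^{1/32}<9$.

For part 2, (H1) holds with $\varepsilon_V(s)=s^2/8+\eta(s)$ and $\varepsilon_W=\eta$. Since $\eta$ grows at most linearly, there is $P=P(\eta)$ such that $p^2/8-\eta(p)>\varepsilon_V(2)$ for all $p>P$. This gives (H2). By (1.2), for $r\le1$,
$$\frac{\omega(r)}r\le4P\exp\Big(\int_0^1\frac{\varepsilon_V(s)}{2s}\,ds+\int_0^{4P}\frac{e^{\eta(p)/2}-1}{p}\,dp\Big).$$
The right side is finite and depends only on $\eta$. Subdividing segments gives the global Lipschitz bound. ∎

## 4. The interior estimate

We localize the argument by adding a multiple of $u$ itself to the penalty.

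**Proposition 5.** Let $u\in C^2(B_2)$ be convex and satisfy (1.1), and let $\alpha=\sqrt{\lambda/\Lambda}<1$. Assume that $u\ge u(0)=0$, that $|\nabla u|\le1$, and that $u\ge d>0$ on $\partial B_1$. Then
$$u(x)\le6\Big(\frac{8n}{(1-\alpha)d}\Big)^\alpha|x|^{1+\alpha}\qquad(x\in B_2).$$

*Proof.* Necessarily $d\le1$. Set
$$K=\frac2d,\qquad r_0=\frac{1-\alpha}{4nK},\qquad m(r)=3r\Big(\frac r{r_0}\Big)^\alpha-\frac{r^2}{r_0}.$$
On $[0,r_0]$ we have
$$0\le m(r)\le3r,\qquad m(r_0)=2r_0,\qquad(1+\alpha)m-rm'=4nKr^2. \tag{4.1}$$
On the compact set $\{|z|\le1,\ r\le r_0,\ 0\le t\le1\}$, consider
$$F=G-t(1-t)\big(m(r)+Kr\,u(z)\big).$$
Since $|\nabla u|\le1$, we have $G\le2t(1-t)r$. So $F\le0$ if $|z|=1$, if $r\in\{0,r_0\}$, or if $t\in\{0,1\}$.

Suppose that $F$ has a positive maximum. It is then interior, with $r>0$. By (2.2), at that point,
$$\langle y_1-y_0,h\rangle=rm'+Kr\,u(z),\qquad\bar A\le A':=\big(1+t(1-t)Kr\big)A.$$
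Put $\beta=\alpha(1-nKr)\in(0,1)$. Differentiate $F$ twice along (2.3), using (2.4):
$$0\ge\bar A[h]-\beta^2A'[h]+2(1+\beta)\,\Xi,$$
where
$$\Xi=(1+\beta)m-rm'+\beta Kr\,u(z)-\beta(1-2t)Kr\,\langle y,h\rangle .$$
By (4.1), $u\ge0$ and $|y|\le1$,
$$\Xi\ge4nKr^2-3nKr^2-Kr^2\ge0.$$
Thus $\bar A[h]\le\beta^2A'[h]$. Lemma 1 and (1.1) give
$$\alpha^2=\frac\lambda\Lambda\le\beta^2\Big(1+\frac{Kr}4\Big)^n\le\alpha^2e^{-2nKr+nKr/4}<\alpha^2,$$
a contradiction. Hence $F\le0$.

For $|x|\le r_0/2$, take $z=0$, $h=2x$ and $t=\frac12$. This gives
$$u(x)\le u(x)+u(-x)\le\tfrac12m(2|x|)\le6r_0^{-\alpha}|x|^{1+\alpha}.$$
For $|x|\ge r_0/2$, the same bound follows from $u(x)\le|x|$. ∎

**Proof of Theorem B, part 1.** After a translation and a dilation, which preserve $\lambda/\Lambda$, assume that $u$ is defined near $\overline B_5$. Its Monge–Ampère measure is $f\,dx$ with $\lambda\le f\le\Lambda$.

Choose smooth $f_j\to f$ in $L^1(B_5)$ with $\lambda\le f_j\le\Lambda$, and smooth $g_j\to u$ uniformly on $\partial B_5$. By [CNS], the problem
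$$\det D^2u_j=f_j\ \text{ in }B_5,\qquad u_j=g_j\ \text{ on }\partial B_5$$
has a smooth convex solution. By the comparison principle and the stability of the Dirichlet problem [Gu, Ch. 1], $u_j\to u$ locally uniformly. In particular, $|\nabla u_j|\le L$ on $B_4$, with $L$ independent of $j$.

Let $\mathcal R_j$ be the remainder of $u_j$. For $|x|\le1$ and $|e|=1$, convexity gives
$$\mathcal R_j(x,e)\ge u_j(x+e)+u_j(x)-2u_j(x+e/2).$$
By strict convexity of $u$ and compactness, the right side has a positive lower bound independent of $x$, $e$ and large $j$.

Apply Proposition 5 to $\mathcal R_j(x,\cdot)/(2L)$. We get $\mathcal R_j(x,h)\le C|h|^{1+\alpha}$ for $|x|\le1$ and $|h|<2$, with $C$ independent of $j$. By Lemma 3, the $\nabla u_j$ are bounded in $C^\alpha(B_1)$. Hence $u\in C^{1,\alpha}(B_1)$. ∎

## 5. Optimality of the exponents

Like Wang's planar examples [W], ours is homogeneous under an anisotropic scaling.

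**Proposition 6.** There are absolute constants $c_1,C_1,\alpha_0>0$ with the following property. For $0<\alpha<\alpha_0$, there is a strictly convex $u\in C^1(\mathbb R^3)\cap C^2(\mathbb R^3\setminus\{0\})$ with $u(x,0,0)=|x|^{1+\alpha}/\alpha$ and
$$c_1\le\det D^2u\le C_1\alpha^{-2}\quad\text{on }\mathbb R^3\setminus\{0\}.$$

*Proof.* Below, $o(1)$ and $O(\cdot)$ refer to $\alpha\to0$ and are uniform in the other variables. Put
$$\theta=\frac1{1+\alpha},\qquad\kappa=\frac{1-\alpha}2,\qquad q=\frac4{3-2\theta}.$$
Then $q(1-\theta\kappa)=2$ and $(\theta,\kappa,q)\to(1,\frac12,4)$.

Define an even function $g\in C^2(\mathbb R)$ by
$$g(\tau)=\frac{\tau^{1+\alpha}}\alpha+\tau^\kappa\quad(\tau\ge1),$$
$$g''(\tau)=g''(1)+6(1-\tau)+N(\alpha-\tau)_+\quad(0\le\tau\le1),$$
where $N$ is chosen so that $g'(0)=0$. Since $g'(1)=\alpha^{-1}+O(1)$ and $g''(1)=\frac34+o(1)$, we have $N=(2+o(1))\alpha^{-3}$. In particular, $g''>0$ everywhere.

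For $(x,y)\in\mathbb R\times\mathbb R^2$ with $\rho=|y|>0$, set
$$u(x,y)=\rho^qg(\tau),\qquad\tau=x\rho^{-q\theta}.$$
Where $|\tau|\ge1$ this reads
$$u=\frac{|x|^{1+\alpha}}\alpha+|y|^2|x|^\kappa, \tag{5.1}$$
and we use (5.1) to define $u$ on $\{y=0\}$. Then $u$ is $C^2$ away from the origin. It satisfies $u(s^\theta x,s^{1/q}y)=s\,u(x,y)$ for $s>0$, with $\theta<1$ and $1/q<1$. So it is $C^1$ at the origin, with $\nabla u(0)=0$.

By symmetry, assume $\tau\ge0$. Put
$$E=g-\theta\tau g',\qquad H=(1-\theta)g',\qquad\text{so that}\quad E'=H-\theta\tau g''.$$
Then
$$u_{xx}=\rho^{q-2q\theta}g'',\qquad \frac{u_\rho}\rho=q\rho^{q-2}E,$$
$$u_{x\rho}=q\rho^{q-1-q\theta}E',\qquad u_{\rho\rho}=q\rho^{q-2}\big((q-1)E-q\theta\tau E'\big).$$
In $\det D^2u=(u_\rho/\rho)(u_{xx}u_{\rho\rho}-u_{x\rho}^2)$ the powers of $\rho$ cancel, and we obtain
$$\det D^2u=q^2EQ,\qquad Q=g''\big((q-1)E+q\theta\tau H\big)-qH^2.$$
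The Hessian is positive definite wherever $E>0$ and $Q>0$. We check three regions.

*The region $\tau\ge1$.* Here $E=(2/q)\tau^\kappa>0$, and (5.1) gives
$$\det D^2u=4\big(1+\alpha-\kappa(1+\kappa)\tau^{\kappa-1-\alpha}\big)\in[1+o(1),\,4+o(1)].$$
On $\{y=0,\ x\ne0\}$, the Hessian is diagonal and positive, with determinant $4(1+\alpha)$.

*The region $\alpha\le\tau\le1$.* Write $s=1-\tau$. Then $g''=\frac34+6s+o(1)$. Since $H(1)=1+o(1)$ and $H'=O(\alpha)$, we have $H=1+o(1)$. Integrating $E'$ from $E(1)=\frac12+o(1)$ gives
$$E=\tfrac12-\tfrac14s+\tfrac{21}8s^2-2s^3+o(1)\ \ge\ \tfrac12-\tfrac14s+o(1).$$
Therefore
$$Q\ge\big(\tfrac34+6s\big)\big(\tfrac{11}2-\tfrac{19}4s\big)-4+o(1)\ge\tfrac18+o(1).$$
The last step uses concavity in $s$ and the endpoint values $\frac18$ and $\frac{17}{16}$. Both $E$ and $Q$ are $O(1)$ in this region.

*The region $0\le\tau\le\alpha$.* Here $6\le g''\le3\alpha^{-2}$ and $0\le H\le1+o(1)$. Hence $-3/\alpha\le E'\le2$. Since $E(\alpha)=\frac78+o(1)$, we get $\frac78+o(1)\le E\le4$. Consequently
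$$6\cdot3\cdot\tfrac78-4+o(1)\le Q\le O(\alpha^{-2}).$$

This proves the determinant bounds, and shows that $D^2u>0$ away from the origin. The derivative of $u$ along any line is then continuous and strictly increasing. So $u$ is strictly convex. ∎

**Proof of Theorem B, part 2.** The function $u$ is differentiable at $0$, so its Monge–Ampère measure has no atom there. It is therefore an Alexandrov solution, with $\Lambda/\lambda=C_0\alpha^{-2}$ for $C_0=C_1/c_1$. It is not $C^{1,\beta}$ near $0$ for any $\beta>\alpha$.

Given $\lambda,\Lambda$, take $\alpha=\sqrt{C_0\lambda/\Lambda}$ and multiply $u$ by a suitable constant. If $C>\sqrt{C_0}\max(1,\alpha_0^{-1})$, the condition $\beta<1$ ensures that $\alpha<\min(\alpha_0,\beta)$. For $n>3$, add $\frac12\sum_{i>3}x_i^2$. ∎

**Proof of Theorem A, part 3.** Write $X=(x,y)$ and choose $K\ge1+\max_{\overline B_2}u$. In $B_2$, let $\tilde u$ be a regularized maximum of $u$ and $K(|X|^2-1)$, equal to the maximum wherever the two differ by at least $\frac12$. Outside $B_2$, let $\tilde u=K(|X|^2-1)$.

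Then $\tilde u=u$ near $0$. Away from $0$, the function $\tilde u$ is $C^2$ with positive definite Hessian. Thus $\nabla\tilde u$ is a homeomorphism of $\mathbb R^3$. It is the Brenier map from $e^{-V}dX$ to $\gamma_3$, where
$$V=\tfrac12|\nabla\tilde u|^2-\log\det D^2\tilde u+\tfrac32\log2\pi.$$

The function $V$ is continuous away from $0$ and quadratic outside $B_2$. On a small ball about $0$, there is a constant $v$ with
$$|V-v|\le\tfrac12\log(C_0\alpha^{-2})+1.$$
Let $\chi$ be a cutoff supported in this ball and equal to $1$ near $0$. The continuous function $\chi v+(1-\chi)V$ is within distance $1$ of a smooth function $V_0$ that is quadratic outside a compact set. So $D^2V_0$ is bounded and
$$\operatorname{osc}(V-V_0)\le\log(C_0\alpha^{-2})+4.$$

Dilating the source makes $D^2V_0\le I$, without changing this oscillation or the Hölder exponent of the map. Take $\alpha=e^2\sqrt{C_0}\,e^{-\delta/2}$, and choose $C$ large as before. For $n>3$, take products with $\gamma_{n-3}$. ∎

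## 6. Proof of Theorem D

Define $\sigma:[0,\ell)\to[0,\infty)$ by
$$\Phi(\sigma(t))=\frac12+\frac1Z\int_0^te^{-w}.$$
Then
$$\sigma(0)=0,\qquad\sigma'(0)=\frac{\sqrt{2\pi}}Z,\qquad\sigma'>0,\qquad\frac{\sigma''}{\sigma'}=\sigma\sigma'-w'. \tag{6.1}$$

**Step 1: $\sigma$ is convex.** Suppose not. Then there are an affine function $l$ and points $0<t_1<t_2<t_3<\ell$ at which $\sigma-l$ has signs $-,+,-$. The slope $l'$ is positive because $\sigma$ increases.

Let $\Delta=\Phi(\sigma)-\Phi(l)$, so that $\Delta(\ell-)\ge0$. The derivative $\Delta'$ has the sign of
$$k=\frac{l^2}2-w+\log\frac{\sqrt{2\pi}}{Zl'},$$
and $k'=l'l-w'$ is concave. By the mean value theorem, $k$ has signs $+,-,+$ at some points $s_1<s_2<s_3$ of $(t_1,\ell)$. So $k'$ is negative somewhere in $(s_1,s_2)$ and positive somewhere in $(s_2,s_3)$.

It is also positive somewhere in $[0,s_1)$. Indeed, if $l(0)>0$, then $k'(0)>0$. If $l(0)\le0$, then $\Delta(0)\ge0>\Delta(t_1)$, so $k$ is negative somewhere in $(0,t_1)$, whereas $k(s_1)>0$.

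The sign pattern $+,-,+$ is impossible for the concave function $k'$.

**Step 2: a touching point.** By Section 3.1, we may assume that the data are regular and that $\operatorname{diam}\Omega<2\ell$. Mollification leaves $\mu=\gamma_n$ unchanged. Let $S=T^{-1}=\nabla\psi$, so that
$$\log\det D^2\psi=\tfrac12|S|^2-W+\text{const}. \tag{6.2}$$
For distinct $y_0,y_1\in\Omega$, put
$$h=y_1-y_0,\qquad r=|h|,\qquad e=h/r,\qquad p=S(y_1)-S(y_0).$$
We claim that
$$\langle p,e\rangle\ge2\sigma(r/2). \tag{6.3}$$

Suppose that the infimum of $\langle p,e\rangle-2\sigma(r/2)$ is $-\epsilon<0$. It is finite because $\langle p,e\rangle>0$. For the same reason, $r$ stays away from $0$ along a minimizing sequence.

Pass to a subsequence along which $y_0$ and $y_1$ converge. If $|S(y_1)|\to\infty$, Lemma 4 gives $\langle S(y_1),e\rangle\to+\infty$. Likewise, if $|S(y_0)|\to\infty$, then $-\langle S(y_0),e\rangle\to+\infty$. So both $S(y_i)$ stay bounded, and the infimum is attained in $\Omega\times\Omega$.

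Put $s(r)=2\sigma(r/2)-\epsilon$ and $N(h)=|h|\,s(|h|)$. The function $\langle p,h\rangle-N(h)$ is nonnegative and vanishes at the minimizer. There $s=\langle p,e\rangle>0$, $s'>0$ and $s''\ge0$. Hence $D^2N\ge0$.

**Step 3: the contradiction.** Let $B_i=D^2\psi(y_i)$. The first-order conditions give $B_0h=B_1h=(s+rs')e-p$. Hence
$$B_1[h]=r^2s',\qquad\langle B_1h,p\rangle=(s+rs')s-|p|^2\le rss'.$$
Set
$$J=\langle\nabla\log\det D^2\psi(y_1)-\nabla\log\det D^2\psi(y_0),h\rangle.$$
By (6.2), (1.3) and (6.1), with $\sigma$, $w$ and their derivatives evaluated at $r/2$,
$$J\le rss'-2rw'=2r\frac{\sigma''}{\sigma'}-\epsilon r\sigma'. \tag{6.4}$$

Now move $y_1$ with velocity $\xi$ and $y_0$ with velocity $\zeta$. The second-order condition is
$$D^3\psi(y_1)[h,\xi,\xi]-D^3\psi(y_0)[h,\zeta,\zeta]\ge D^2N[\xi-\zeta]-2\langle B_1\xi-B_0\zeta,\xi-\zeta\rangle. \tag{6.5}$$
Since $B_0h=B_1h$, there is a $B_1$-orthonormal basis $(v_i)$ with $B_0v_i=b_iB_1v_i$, where $b_i>0$, $b_1=1$ and $v_1=e/\sqrt{s'}$. Choose
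$$\xi_i=v_i,\qquad\zeta_1=-v_1,\qquad\zeta_i=v_i/\sqrt{b_i}\quad(i\ge2).$$
Then $\sum\xi_i\otimes\xi_i=B_1^{-1}$ and $\sum\zeta_i\otimes\zeta_i=B_0^{-1}$. So the left sides of (6.5) sum to $J$.

For $i\ge2$ the right side of (6.5) is nonnegative, because
$$\langle B_1\xi_i-B_0\zeta_i,\xi_i-\zeta_i\rangle=(1-\sqrt{b_i})(1-1/\sqrt{b_i})\le0.$$
For $i=1$ it equals
$$\frac{4(2s'+rs'')}{s'}-8=2r\frac{\sigma''}{\sigma'}.$$
Thus $J\ge2r\sigma''/\sigma'$, contradicting (6.4). This proves (6.3).

By (6.3) and Step 1, $|S(y_1)-S(y_0)|\ge\sigma'(0)|y_1-y_0|$. That is, $\operatorname{Lip}(T)\le Z/\sqrt{2\pi}$.

For (1.4), take $\ell=\infty$ and $w(t)=t^2/2-Lt$. Then (1.3) holds and $Z=2\sqrt{2\pi}\,\Phi(L)e^{L^2/2}$. For $\nu\propto e^{L|\langle y,e_1\rangle|}\gamma_n$, the Brenier map is a product map whose first component is the odd extension of $\sigma^{-1}$. Its derivative at $0$ is $Z/\sqrt{2\pi}$, so equality holds. ∎
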